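\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\def\bB{{\mathbb B}}
\def\bC{{\mathbb C}}
\def\bH{{\mathbb H}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\cA{{\mathscr A}}
\def\cF{{\mathscr F}}
\def\cH{{\mathscr H}}
\def\cS{{\mathscr S}}
\def\cY{{\mathscr Y}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\fk{{\mathfrak k}}
\def\fs{{\mathfrak s}}
\def\dbar{\overline{\partial}}
\def\phi{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Hyperbolicity, cusp forms and congruence covers]{Hyperbolicity, cusp forms and congruence covers of locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Kobayashi hyperbolicity, bounded symmetric domains, congruence subgroups, cusp forms.}
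\subjclass[2020]{Primary: 32Q45, 32M15; Secondary: 14G35, 14K10.}

\begin{abstract}
Let $X$ be the quotient of a bounded symmetric domain by a neat arithmetic group. We show that the compactification of \emph{every} congruence cover of $X$ is Kobayashi hyperbolic modulo its boundary and its totally geodesic subvarieties of volume at most $v$, where $v$ does not depend on the cover. No ramification along the boundary is required. The proof produces cusp forms of fixed weight and arbitrarily high order. We make the exceptional set explicit for moduli spaces of abelian varieties with a torsion point.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a complex space with Kobayashi pseudo-distance $d_Y$ \cite{Kob}. One calls $Y$ hyperbolic modulo a subset $W$ when $d_Y(x,y)>0$ for all $x\notin W$ and all $y\neq x$. This forces every entire curve to lie in $W$. When $W$ is not empty, no general converse is available, even for compact $Y$.

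Throughout, $G\subset \operatorname{GL}_d$ is a connected semisimple $\bQ$-group without compact $\bQ$-factor, whose symmetric space is a bounded symmetric domain $\bB$. We fix a neat arithmetic subgroup $\Gamma\subset G(\bZ)\cap G(\bR)^+$ and put $X:=\bB/\Gamma$. A \emph{congruence cover} is a cover $\pi:X'=\bB/\Gamma'\to X$ such that $\Gamma'$ contains the kernel $\Gamma(q)$ of $\Gamma\to \operatorname{GL}_d(\bZ/q)$ for some $q$. We write $\overline{X'}$ for any smooth projective toroidal compactification with simple normal crossings boundary $D'$ \cite{AMRT}. Volumes refer to the Bergman metric.

Rousseau \cite{Rou} proved that there exists a cover $X'$ for which $\overline{X'}$ is hyperbolic modulo $D'$, strengthening a theorem of Nadel \cite{Nad} on entire curves. Brunebarbe \cite{Bru1} and Cadorel \cite{Cad} showed that one can also make all subvarieties of $X'$ of general type, and there are versions for period maps \cite{Bru2,Den}. All these results use covers which are highly ramified along \emph{every} boundary component. Many natural covers are not of this kind, for instance those obtained by marking a torsion point or a flag of subgroups on an abelian variety. Some of them contain rational curves however large the level is.

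Our main result treats all congruence covers at once.

\begin{thm}\label{main}
There is a constant $v=v(G,\Gamma)$ with the following property. Every congruence cover $X'$ of $X$ contains a closed algebraic subset $Z'$, which is a union of non-compact totally geodesic subvarieties of $X'$ of volume at most $v$, such that $\overline{X'}$ is Kobayashi hyperbolic modulo $D'\cup Z'$. Every subvariety of $\overline{X'}$ not contained in $D'\cup Z'$ is of general type.
\end{thm}

The volume is measured in $X'$, not in $X$. For this reason $Z'$ is often empty, and the theorem contains the one of \cite{Rou}.

\begin{corollary}\label{cor}
\begin{enumerate}
\item There is an integer $q_0$ such that a congruence cover $\overline{X'}$ is hyperbolic modulo $D'$ whenever $\Gamma'\subset\Gamma(q)$ for some $q\geq q_0$, and also whenever $\Gamma'$ has solvable image modulo some prime $q\geq q_0$.
\item If $G$ is almost simple over $\bQ$, there is a finite union $Z\subsetneq X$ of special subvarieties such that $\overline{X'}$ is hyperbolic modulo $D'\cup\pi^{-1}(Z)$ for all but finitely many congruence covers.
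\end{enumerate}
\end{corollary}

The second part gives the Green--Griffiths--Lang conjecture for these covers, in the strong form stated in \cite{Rou}. For $G=\operatorname{Sp}_{2g}$ with $g\geq2$, every connected finite \'etale cover is a congruence cover \cite{BMS}. In general the congruence condition is needed: the modular curve of level $3$ has \'etale covers of genus $0$ and of any degree. Our constant $v$ is not effective, and we do not prove that it depends on $\bB$ alone.

Theorem \ref{main} follows from the criteria of \cite{Rou} and \cite{Cad} once enough cusp forms are available. These are supplied by

\begin{thm}\label{cusp}
There is an integer $l$ such that for every $m\geq1$ there is a constant $v$ with the following property. On every congruence cover $X'$, the common zeros in $X'$ of the sections of
$$l(K_{\overline{X'}}+D')-mD'$$
lie in a closed algebraic subset which is a union of non-compact totally geodesic subvarieties of volume at most $v$.
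\end{thm}

We apply this to Siegel modular varieties. Let $\cA_g(3;q)$ be a connected component of the moduli space of principally polarized abelian varieties $A$ of dimension $g$, with a level-$3$ structure and a point $Q$ of order $q$.

\begin{thm}\label{siegel}
There is an integer $c=c(g)\geq 1$ such that, for every $q$, the variety $\overline{\cA_g(3;q)}$ is hyperbolic modulo the boundary and the locus where $cQ$ lies in an abelian subvariety $A'\subsetneq A$ of degree at most $c$.
\end{thm}

Several earlier results deal with covers which are not highly ramified. Borisov \cite{Bor} showed that all but finitely many subgroups of finite index in $\operatorname{Sp}(4,\bZ)$ give threefolds of general type. Torsion covers of Hilbert modular varieties were treated by Bakker and Tsimerman \cite{BT} and by Memariansorkhabi \cite{Mem}. Theorem \ref{siegel} is a counterpart, for the Kobayashi distance, of the geometric torsion conjecture proved by Looper and Yap \cite{LY}; see also \cite{GG}.

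Here is the idea of the proof. The weakly ramified boundary components near a point of $X'$ generate an algebraic subgroup $H\subset G$. By induction on $\dim H$, we construct singular metrics on the infinite covers of $X$ attached to the normalizers of these groups. Each step adds only a compact set of poles, which we locate by Hodge theory. Strong approximation then allows us to assemble the metrics on any congruence cover. The use of spaces \'etale over a projective variety, and of $L^2$ sections on them, is inspired by Nori's weak Lefschetz theorem \cite{No1} and its analytic proofs \cite{NR,TCM}. The $L^2$ estimate with a compact error term goes back to H\"ormander \cite{Hor}.

\section{Spaces of subgroups}\label{spaces}

Put $n=\dim X$ and $dd^c=\frac{i}{2\pi}\partial\dbar$. We write $(P_0,D_0)$ for a fixed compactification of $X$ as above, and $\sigma$ for the canonical section of $\mathcal O(D_0)$, with a smooth norm $|\sigma|\leq1$. Let $A_0$ be a very ample line bundle on $P_0$ with K\"ahler curvature form $\omega_0$. Pull-backs are usually omitted from the notation.

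A \emph{model} is a smooth projective variety $P$ with a birational morphism to $P_0$, such that the preimage $D$ of $D_0$ has simple normal crossings. Any two models are dominated by a third, and any nonzero ideal sheaf becomes invertible on a higher model. Let $\widetilde P:=(P\setminus D)\times_X\bB$. This is a $\Gamma$-cover of $P\setminus D$ with unipotent local monodromy.

Let $\cH$ be the set of Zariski closures of subgroups of $\Gamma$ generated by unipotent elements. It is a countable set of connected $\bQ$-groups. The \emph{join} of several members, that is the algebraic group they generate, is again a member. Let $\cH^\circ\subset\cH$ consist of the groups which contain no nontrivial member of $\cH$ normal in $G$. By the Borel density theorem, every nontrivial $H\in\cH^\circ$ has infinitely many $\Gamma$-conjugates.

The $\Gamma$-set $\cH^\circ$ defines a locally constant sheaf of sets on $P\setminus D$. Let
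$$p:\cY(P)\to P$$
be the \'etal\'e space of its direct image on $P$. A point of $\cY(P)$ is a pair $(x,H)$, where $H$ belongs to the nearby fibre at $x$ and is normalized by the local monodromy at $x$. The space $\cY(P)$ is a Hausdorff complex manifold and $p$ is a local biholomorphism. Its connected components correspond to the $\Gamma$-conjugacy classes in $\cH^\circ$. For a higher model $P'$, the fibre product $\cY(P)\times_PP'$ is a dense open subset of $\cY(P')$. Compactly supported functions are pulled back to it and extended by zero.

Since $p$ is a local homeomorphism, a compact set $K\subset\cY(P)$ has the following finiteness property.
\begin{itemize}
\item[(F)] Every point of $P$ has a neighbourhood $U$ such that $K\cap p^{-1}(U)$ is covered by finitely many sections $H_1,\dots,H_s$ of $p$ over $U$.
\end{itemize}

A \emph{Green function} is a function $\phi$ which is locally the sum of a smooth function and of $c\log|f|^2$, with $c\in\bQ_{\geq0}$ and $f\not\equiv0$ holomorphic. Its \emph{poles} are the points where it equals $-\infty$. We write $\{dd^c\phi\}$ for the smooth part of $dd^c\phi$, so that $dd^c\phi\geq\{dd^c\phi\}$. It is the curvature of a smooth metric on the $\mathbb Q$-line bundle opposite to the divisor of $\phi$.

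A \emph{form of size $\eta\in\bQ_{>0}$} on $P$ is a K\"ahler form
$$\alpha=\eta\,\omega_0+\{dd^c\beta\},$$
where $\beta$ is a Green function on $P$. By Kodaira's lemma and scaling, every model carries forms of every size. Sizes add when forms are added, including forms pulled back from lower models.

To a compactly supported Green function $\phi$ on $\cY(P)$ we attach
\begin{equation}\label{Phi}
\Phi(x,H):=\sum_{H'\subset H}\phi(x,H'),
\end{equation}
where $(x,H')$ runs over $p^{-1}(x)$. Apply (F) to the support of $\phi$. On each component of $p^{-1}(U)$, the function $\Phi$ is the pull-back of the sum of those $\phi(\cdot,H_j)$ for which $H_j\subset H$. In particular $\Phi$ is a Green function.

We now bring in Hodge theory. The rational Lie algebra $\fg$ of $G$ carries a polarized integral variation of Hodge structure of weight $0$ on $X$. The bracket is a morphism, and the Weil operator is the Cartan involution. Let $N_i\in\fg$ be the logarithms of the local monodromies at $x\in P$. By \cite{Sch,CK}, $\fg$ has a limit mixed Hodge structure at $x$, well defined up to $\exp(\sum\bC\operatorname{ad}N_i)$. Its weight filtration is the monodromy filtration of any combination of the $N_i$ with positive coefficients, and the $N_i$ have type $(-1,-1)$. For $x\notin D$ it is the given pure structure.

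We call $(x,H)\in\cY(P)$ a \emph{Hodge point} if $\fh=\operatorname{Lie}H$ contains a nonzero rational subspace which is spanned by nilpotent elements, is stable under the local monodromy at $x$, and is a mixed Hodge substructure at $x$. If $(x,H')$ is a Hodge point, so is every $(x,H)$ with $H\supset H'$. By the above description of limits, the preimages of a Hodge point in $\cY(P)\times_PP'$ are Hodge points of $\cY(P')$.

The next proof adapts Andr\'e's argument for the normality of monodromy \cite{And}.

\begin{proposition}\label{hodge}
Let $T\subset\cY(P)$ be a compact connected analytic subset. If one point of $T$ is a Hodge point, then all points of $T$ are.
\end{proposition}

\begin{proof}
As $T$ is finite over $P$, it is projective. It therefore suffices to treat the image of a map $f:C\to\cY(P)$ from a smooth connected projective curve.

Let $D_i$, $i\in I$, be the components of $D$ containing $pf(C)$. Choose nonzero rational sections $\xi_i$ of the pull-backs to $C$ of their normal bundles. The limits in these normal directions form an admissible variation of mixed Hodge structure on a Zariski open subset of $C$ \cite{CK,Kas}. Locally, if the period map is $\exp(\sum\frac{\log z_j}{2\pi i}N_j)\cdot F(z)$ with $F$ holomorphic, one replaces $\log z_i$ by $\log\xi_i$ for $i\in I$, restricts to $C$, and uses the monodromy filtration of $\sum_{i\in I}N_i$. At a puncture $c$, the relative weight filtration is the monodromy filtration of the sum of all the $N_j$ at $pf(c)$ \cite{CK}. Thus at every $c\in C$, the fibre or the limit $\fg_c$ of this variation is a limit mixed Hodge structure at $pf(c)$. Its monodromy acts through $\Gamma$ and preserves $\fh$.

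By the theorem of the fixed part \cite[4.19]{SZ}, the monodromy invariants in any tensor construction form a constant subvariation. Hence they form a mixed Hodge substructure at each $c\in C$, punctures included, and this structure does not depend on $c$. Let $M_c$ be the Mumford--Tate group of $\fg_c$. It is a connected $\bQ$-group whose invariant rational subspaces in tensor constructions are the mixed Hodge substructures.

Suppose that $\fk_0\subset\fh$ makes $f(c_0)$ a Hodge point. Let $\fk\subset\fh$ be the span of the monodromy translates of $\fk_0$. It is spanned by nilpotent elements. Since the monodromy preserves a lattice, it fixes a generator $w$ of $(\det\fk)^{\otimes2}$. For $g\in M_{c_0}(\bQ)$ it therefore fixes $gw$. So $g\fk$ is stable under monodromy and contains $g\fk_0=\fk_0$, whence $g\fk=\fk$.

It follows that $\bQ w$ is a mixed Hodge substructure at $c_0$, and so at every $c\in C$. Hence $M_c$ preserves $\fk$, and $\fk$ is a mixed Hodge substructure of $\fg_c$. The same holds for the span of its translates under the local monodromy at $pf(c)$, because the $N_j$ have type $(-1,-1)$. This span lies in $\fh$ and makes $f(c)$ a Hodge point.
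\end{proof}

\section{Metrics with positive curvature at infinity}

If $Y$ is a connected component of $\cY(P)$ and $P'$ is a higher model, we write $Y(P')$ for the corresponding component of $\cY(P')$. This section shows how to correct a metric whose curvature is negative only on a compact set.

\begin{thm}\label{key}
Let $\alpha$ be a form of some size on $P$, and let $\phi$ be a compactly supported Green function on $\cY(P)$ whose poles are Hodge points. Let $Y$ be a non-compact component of $\cY(P)$ on which
$$\theta:=\alpha+\{dd^c\Phi\}$$
is semipositive outside a compact set $K$. Then for every $\eta>0$ there are a higher model $P'$, a form $\alpha'$ of size at most $\eta$ on $P'$, and a compactly supported Green function $\chi$ on $Y(P')$, whose poles are Hodge points, such that
$$\theta+\alpha'+\{dd^c\chi\}\geq0\quad\text{on }Y(P').$$
\end{thm}

The proof takes three steps, after some preparation. Adding a form $\omega$ of small size to $\alpha$, we may assume that $\theta\geq\omega$ outside $K$. Let $M$ be the hermitian $\bQ$-line bundle on $Y$ with curvature $\theta$ defined by $\alpha$ and $\Phi$. Fix a compact neighbourhood $K'$ of $K$.

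Choose finitely many unit coordinate polydiscs $U\subset P$, called \emph{charts}, such that the smaller polydiscs $\frac14U$ cover $P$. Each chart is taken relatively compact in a larger polydisc, in which $D$ is a union of coordinate hyperplanes and (F) holds for the support of $\phi$. A \emph{sheet} is a connected component $\Omega$ of $Y\cap p^{-1}(U)$. On each sheet, $M$ is pulled back from one of finitely many hermitian $\bQ$-line bundles on $U$.

If $D\cap U=\{z_1\cdots z_h=0\}$, a sheet corresponds to an orbit $\bZ^h/\Lambda$ of the local monodromy. The subgroup $\Lambda$ is saturated, since a unipotent element normalizes $H$ as soon as one of its nonzero powers does. Let $J$ be the set of $j\leq h$ such that the $j$-th basis vector is not in $\Lambda$. Then $\Omega$ is the product of a covering of $(\Delta^*)^J$ with a polydisc. We call $\log z_j$ $(j\in J)$ and $z_j$ $(j\notin J)$ its \emph{logarithmic coordinates}. A basis $(c_{aj})_a$ of the annihilator of $\Lambda$ gives holomorphic functions
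$$w_a=\sum_{j\in J}c_{aj}\log z_j$$
on $\Omega$, which separate the points in the fibres of $p$. On a higher model, $\Omega$ determines a component $\Omega(P')$ of the preimage of $U$ in $Y(P')$. The $w_a$ extend holomorphically to $\Omega(P')$, because a meromorphic function with a single-valued logarithm off the boundary has neither zeros nor poles.

Next we define a complete metric on $Y$. Let $\sigma_i$ be the canonical section of a component $D_i$ of $D$, and let $t_i=-\log|\sigma_i|^2$. For $t_*$ large, the loop around $D_i$ is well defined over $\{t_i>t_*\}$. Let $Y_i$ be the set of points $(x,H)\in Y$ over this region such that the loop does not normalize $H$. It is open and closed in the preimage of the region, and has no point over $D_i$. We take $t_*$ so large that every $Y_i$ misses $K'$.

Fix a smooth function $0\leq\varsigma\leq1$ on $\bR$, equal to $0$ for $t\leq t_*+1$ and to $1$ for $t\geq t_*+2$. On $Y_i$ put
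$$\lambda_i=\varsigma(t_i)\,t_i,\qquad \ell_i=\varsigma(t_i)\log t_i,\qquad \Theta_i=dt_i\wedge d^ct_i,$$
and extend these by zero. Let $\lambda=\sum\lambda_i$ and $\ell=\sum\ell_i$. Then $e^\lambda\leq C|\sigma|^{-2}$ and $dd^c\lambda_i=O(\omega)$. For small $\delta>0$, the K\"ahler form
\begin{equation}\label{poinc}
\widehat\omega:=\omega-\delta\,dd^c\ell\ \asymp\ \omega+\sum t_i^{-2}\Theta_i
\end{equation}
is uniformly equivalent, over $\frac12U$, to the Poincar\'e metric of each sheet. In particular it is complete.

A holomorphic section $s$ of $kM$ on $Y(P')$ is \emph{$\epsilon$-moderate} if $|s|^{1/k}|\sigma|^\epsilon$ is bounded. A point $y\in Y(P')$ is \emph{free} for $M$ if, for every $\epsilon>0$, some $\epsilon$-moderate section of a positive multiple of $M$ does not vanish at $y$. Sections descend under proper modifications, so the preimages of a non-free point on a higher model are non-free.

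Finally, a \emph{window} is a subset $\{|\zeta|<1/4\}$ of a sheet $\Omega$, where
$$\zeta=(z-z^0,b):\Omega\to\bC^{n+1},$$
with $z^0\in\frac14U$ and $b:\Omega\to\Delta$ holomorphic. Being bounded, $\zeta$ extends to $\Omega(P')$. Its zeros there are the \emph{centres} of the window.

The first step is an interpolation statement.

\begin{proposition}\label{interp}
There is an integer $\nu$ with the following property. Let $P'$ be any higher model, and let $y_0,\dots,y_\nu\in Y(P')$ be centres of pairwise disjoint windows which miss $K'$. Then one of the $y_i$ is free for $M$.
\end{proposition}

\begin{proof}
Let $\zeta_i$ define the windows. The Schwarz lemma bounds $|d\zeta_i|_{\widehat\omega}$ on the windows by a uniform constant. Let $0\leq\tau\leq1$ be smooth on $\bC^{n+1}$, equal to $1$ for $|\zeta|\leq1/8$ and to $0$ for $|\zeta|\geq1/5$. For $0<\epsilon,\kappa<1/2$ put
$$\Psi=-k\delta\ell-(1-\epsilon)\lambda+(n+1)\sum_i\tau(\zeta_i)\log(|\zeta_i|^2+\kappa).$$
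Write $kM=K_Y+E$, give $K_Y$ the metric induced by $\omega$, and multiply the resulting metric on $E$ by $e^{-\Psi}$. Outside $K$, the curvature of $E$ is at least $(k-C)\widehat\omega$, where $C$ does not depend on $k,\epsilon,\kappa$, on the windows or on their number. Fix $k\geq C+1$ such that $kM$ is a line bundle.

Since $\widehat\omega$ is complete, the Bochner--Kodaira inequality gives
$$\|\xi\|^2\leq\|\dbar\xi\|^2+\|\dbar^*\xi\|^2+C'\int_K|\xi|^2$$
for all $E$-valued $(n,1)$-forms in the domains of $\dbar$ and $\dbar^*$. We have $\Psi=0$ on $K'$. So G\aa rding's inequality and Rellich's lemma provide $L^2$ forms $\xi_1,\dots,\xi_\nu$ supported in $K$, independent of $\epsilon$, $\kappa$ and the windows, such that
$$C'\int_K|\xi|^2\leq\tfrac12\big(\|\xi\|^2+\|\dbar\xi\|^2+\|\dbar^*\xi\|^2\big)+\sum_j|\langle\xi,\xi_j\rangle|^2.$$
This defines $\nu$. For $\dbar\xi=0$ we get
$$\|\xi\|^2\leq3\Big(\|\dbar^*\xi\|^2+\sum_j|\langle\xi,\xi_j\rangle|^2\Big).$$
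Let $\Pi$ be the orthogonal projection onto $\ker\dbar$. By the usual duality argument, every $\dbar$-closed $L^2$ form $f$ can be written
\begin{equation}\label{solve}
f=\dbar u+\sum_{j=1}^\nu c_j\Pi\xi_j,\qquad c_j\in\bC,\quad\|u\|^2\leq3\|f\|^2.
\end{equation}

On the sheet of the $i$-th window, let $F_i$ be a frame of $kM$ pulled back from the chart, multiplied by
$$\prod_a\frac{\sinh\big(\epsilon'(w_a-w_a(y_i))\big)}{w_a-w_a(y_i)}.$$
Then $F_i(y_i)\neq0$. If $\epsilon'>0$ is small enough, $F_i$ is square integrable over $\frac12U$ for the measure $e^{k\delta\ell+(1-\epsilon)\lambda}\omega^n$. Indeed, $e^\lambda\omega^n$ is comparable to Lebesgue measure in logarithmic coordinates. The arguments of the $z_j$, $j\in J$, range over the product of a compact torus with a vector space having the $\operatorname{Im}w_a$ as coordinates. The integral of $|F_i|^2$ over these arguments is therefore $O(e^{\epsilon\lambda/2})$, while $e^{k\delta\ell}$ grows polynomially in $\lambda$.

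The $\nu+1$ forms $\dbar(\tau(\zeta_i)F_i)$ are supported where $|\zeta_i|\geq1/8$, so their norms are bounded independently of $\kappa$. By \eqref{solve} there are a unit vector $(a_i)\in\bC^{\nu+1}$ and a section $u$ of bounded norm such that
$$s=\sum_ia_i\tau(\zeta_i)F_i-u$$
is holomorphic. Taking a weak limit, we get the same conclusion for $\kappa=0$.

Apply the mean value inequality in logarithmic coordinates, to $s$ on polydiscs of fixed radius, and to $u$ on polydiscs of radius a small multiple of $|\zeta_i|$. It gives
$$|s|^2\leq Ce^{\epsilon\lambda}\ \text{ on }Y,\qquad |s-a_iF_i|^2\leq C|\zeta_i|^2e^{\epsilon\lambda}\ \text{ where }|\zeta_i|<1/16.$$
Now let $\epsilon$ be so small that $\epsilon\operatorname{mult}_x\sigma<1$ for all $x\in P'$. By the first estimate, $s$ extends to an $\epsilon$-moderate section on $Y(P')$. By the second, restricted to a general arc through $y_i$, we have $s(y_i)=a_iF_i(y_i)$. Thus $s$ is nonzero at some $y_i$. The same index $i$ occurs for arbitrarily small $\epsilon$, and this $y_i$ is free.
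\end{proof}

A curve of non-free points may leave $Y$ through a corner of $D$. The second step shows that one modification of $P$ brings all these ends back.

\begin{proposition}\label{compact}
There is a higher model $P'$ such that, for every positive hermitian $\bQ$-line bundle $A'$ on $P'$, the non-free points of $M+A'$ form a relatively compact subset of $Y(P')$.
\end{proposition}

\begin{proof}
Call a sheet $\Omega$ over $U$ \emph{bad} if some $\Omega(P')$ contains a non-free point for $M$ lying over $\frac14U$. Such a point is a centre of a window in $\Omega$ with $b=0$. The sheets over $U$ are disjoint, and only finitely many of them meet $K'$ over $\frac12U$. Passing to common models, we see from Proposition \ref{interp} that there are only finitely many bad sheets.

Choose $P'$ on which the ideals
$$\mathcal O\Big(-\sum_j\max(c_{aj},0)D_j\Big)+\mathcal O\Big(-\sum_j\max(-c_{aj},0)D_j\Big)$$
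attached to the bad sheets are invertible. For each bad sheet, the monomials $e^{w_a}$ then define holomorphic maps to $\bP^1$ on the preimage of $U$ in $P'$.

Suppose that $(y_i)$ is a sequence of non-free points for $M+A'$ without accumulation point. These points are non-free for $M$ as well, since $A'$ is ample. After extraction, they all lie over $\frac14U$ in $\Omega(P')$ for a single bad sheet $\Omega$, and $p(y_i)$ converges to some $x\in P'$.

Assume first that all the sequences $w_a(y_i)$ are bounded. Then the $e^{w_a}$ are units at $x$. So $\Omega(P')$ is a trivial covering over a neighbourhood of $x$, whose leaves are distinguished by the branches of the $w_a$. The $y_i$ lie in finitely many leaves, and therefore accumulate, a contradiction.

We may thus assume that $w(y_i)\to\infty$, where $w=\pm w_a$ and the sign is chosen so that $e^w$ is bounded near $x$. Over a small chart of $P'$ centred at $x$, the function $w$ takes values in a half-plane. Let $b_i$ be the composition of $w$ with a conformal map of this half-plane onto $\Delta$ which sends $w(y_i)$ to $0$. Then $b_i$ defines a window of $Y(P')$ with centre $y_i$. The points $w(y_i)$ tend to infinity for the hyperbolic distance. Hence, after extraction, these windows are disjoint and eventually miss any given compact set. This contradicts Proposition \ref{interp}, applied with $P'$ and $M+A'$ in place of $P$ and $M$.
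\end{proof}

In the last step we cut off the metric defined by these sections.

\begin{proof}[Proof of Theorem \ref{key}]
Replace $P$ by the model of Proposition \ref{compact} and add to $\alpha$ a form of small size on it. We keep the notation $\omega,M,\lambda,\widehat\omega$ for the new objects. There is now a compact set $K_1\subset Y$ whose interior contains $K$ and all non-free points. Its boundary is not empty, since $Y$ is connected and non-compact.

Let $\epsilon>0$ be rational. There are finitely many sections $s_j$ of some $kM$, without common zero on $\partial K_1$, such that
$$\chi_0:=\frac1k\log\sum|s_j|^2\leq\epsilon\lambda+O(1).$$
Indeed, take $\epsilon'$-moderate sections with $\epsilon'$ small, and use the maximum principle on the polydisc factor of each sheet. We have $\theta+dd^c\chi_0\geq0$.

There is a smooth proper function $r\geq0$ on $Y$ such that $dr$ and $dd^cr$ are bounded for $\widehat\omega$. To obtain it, lift the $\widehat\omega$-distance from a point to the universal cover $\Delta^n$ of each sheet, smooth it with a fixed invariant kernel of compact support, and patch the results with a partition of unity on $P$.

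Add a constant to $\chi_0$ so that $\chi_0>\epsilon(\lambda+r)+1$ on $\partial K_1$. Then choose a compact neighbourhood $K_2$ of $K_1$ such that $\chi_0<\epsilon(\lambda+r)-1$ on $\partial K_2$. Let $R$ exceed both $t_*+2$ and the maximum of $\lambda+r$ on $K_2$. Let $\vartheta$ be smooth and concave, equal to the identity on $(-\infty,R]$, constant on $[R+1,\infty)$, with $|\vartheta''|\leq2$. Put
$$\rho=\tau_0(r/R')\Big(\vartheta(r)+\sum_i\vartheta(\lambda_i)\Big),$$
where $0\leq\tau_0\leq1$ is a compactly supported cut-off equal to $1$ near $0$. The function $\rho$ has compact support, and it equals $\lambda+r$ near $K_2$ when $R'$ is large.

The second factor of $\rho$ is bounded, and so is its gradient for $\widehat\omega$. Hence the terms of $dd^c\rho$ involving derivatives of $\tau_0$ are at least $-\widehat\omega$ for large $R'$. By \eqref{poinc},
$$dd^c\rho\geq-C\omega-\sum_i\big(Ct_i^{-2}+|\vartheta''(t_i)|\big)\Theta_i.$$
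Here and below, $C$ does not depend on $\epsilon$, $R$ or $R'$. As $t_i$ is bounded on $Y_i\cap\operatorname{supp}\rho$, there is a smooth compactly supported function $g\geq0$ on $\bR$, with $\int g\leq C$, such that
$$dd^c\rho\geq-C\omega-\sum_ig(t_i)\,dt_i\wedge d^ct_i.$$
Let $g_2$ satisfy $g_2''=g$ and vanish near $+\infty$. Then $|g_2'|\leq C$, and the functions $g_2(t_i)$ are smooth on $P$. After increasing $C$, the form
$$\alpha':=\epsilon\Big(C\omega+\sum_idd^cg_2(t_i)\Big)$$
is K\"ahler, has size $O(\epsilon)$, and satisfies $\alpha'+\epsilon\,dd^c\rho\geq0$.

Define $\chi$ to be $\chi_0$ on $K_1$, a regularized maximum of $\chi_0$ and $\epsilon\rho$ on $K_2\setminus K_1$, and $\epsilon\rho$ outside $K_2$. It has compact support. Since $\theta\geq0$ outside $K$, we have $\theta+\alpha'+dd^c\chi\geq0$ on $Y$. The poles of $\chi$ form a compact analytic set $T$.

By Proposition \ref{hodge}, a connected component $T_0$ of $T$ either consists of Hodge points or contains none. In the second case $\Phi$ is smooth near $T_0$, and there
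$$\theta+dd^c(-\Phi)=\alpha\geq0.$$
On a small neighbourhood of $T_0$ we then replace $\chi$ by a regularized maximum of $\chi$ and $-\Phi-c$. For large $c$ this changes nothing near the boundary of the neighbourhood. It removes the poles on $T_0$ and preserves the inequality.

Let $\mathfrak b$ be the ideal sheaf generated by the $s_j$ near the remaining poles, and trivial elsewhere. By (F), the products $\prod_{p(y)=x}\mathfrak b_y$ define a coherent ideal sheaf on $P$. On a model $P'$ where this product is invertible, each factor is invertible, so $\chi$ becomes a Green function. We conclude by taking $\epsilon$ small and adding to $\alpha'$ a form of small size on $P'$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $D_I$ be a non-empty intersection of components of $D_0$, with local equations $z_i=0$, $i\in I$. Let $\mathbf a=(a_i)_{i\in I}$ be positive integers. The element $N_{\mathbf a}=\sum a_iN_i$ is nonzero, because the $N_i$ generate a cone of the toroidal fan. It is fixed by the local monodromy at every point of $D_I$. If $H_{\mathbf a}$ is the one-parameter group it generates, then
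$$\Sigma_{\mathbf a}:=\{(x,H_{\mathbf a}):x\in D_I\}$$
is a compact submanifold of $\cY(P_0)$. It consists of Hodge points, since $N_{\mathbf a}$ has type $(-1,-1)$.

\begin{proposition}\label{universal}
Let $\eta>0$ and $a_0\geq1$. There are a model $P$, a form $\alpha$ of size at most $\eta$ on $P$, and a compactly supported Green function $\phi$ on $\cY(P)$ such that
\begin{itemize}
\item $\alpha+\{dd^c\Phi\}\geq0$ on $\cY(P)$,
\item the poles of $\phi$ are Hodge points,
\item $\phi\leq\log\sum_{i\in I}|z_i|^2+O(1)$ near the preimage of $\Sigma_{\mathbf a}$ whenever $\sum a_i<a_0$.
\end{itemize}
\end{proposition}

\begin{proof}
For each of the finitely many $\Sigma_{\mathbf a}$ concerned, take a compactly supported function with the indicated singularity along $\Sigma_{\mathbf a}$ and smooth elsewhere. Their sum is a Green function on a model where the ideals of the $D_I$ are invertible. It has the last two properties. These persist when we add compactly supported Green functions whose poles are Hodge points.

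Let $\cY_h$ be the part of $\cY(P)$ where $\dim H=h$. We take $\phi=0$ on $\cY_0$, so the first property holds there for any $\alpha$. Suppose that it holds on $\cY_0,\dots,\cY_{h-1}$. Let $U$ and $H_1,\dots,H_s$ be given by (F) for the support of $\phi$. For $(x,H)\in\cY_h$ over $U$, let $H_*$ be the join of the $H_j$ contained in $H$. Then $\Phi(\cdot,H)=\Phi(\cdot,H_*)$ near $x$. If $\dim H_*<h$, the inequality holds at $(x,H)$. Otherwise $H=H_*$, which is one of finitely many sections over $U$. As $P$ is compact, the inequality holds outside a compact subset of $\cY_h$.

This compact set meets finitely many components, and they are non-compact. Apply Theorem \ref{key} to each in turn, adding $\chi$ to $\phi$ and $\alpha'$ to $\alpha$. By \eqref{Phi}, this adds $\chi$ to $\Phi$ on $\cY_h$ and leaves $\Phi$ unchanged in lower dimensions. The process ends after finitely many steps, and the sizes added are as small as we like.
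\end{proof}

For a congruence cover $X'=\bB/\Gamma'$ and $H\in\cH$, put
$$\iota(H):=[\Gamma\cap H:\Gamma'\cap H].$$
This number is non-decreasing in $H$ and invariant under conjugation by $\Gamma'$. The congruence hypothesis is used only in the following statement.

\begin{proposition}\label{approx}
Let $\cF\subset\cH$ be finite and let $e\geq1$. There is $e'>e$ such that, for every congruence cover and every $\gamma\in\Gamma$, the join $H$ of any members $H_j$ of $\gamma\cF\gamma^{-1}$ with $\iota(H_j)\leq e$ satisfies $\iota(H)\leq e'$.
\end{proposition}

\begin{proof}
Conjugating $\Gamma'$, we may assume $\gamma=1$, and we may fix the $H_j$. In each $\Gamma\cap H_j$ choose finitely many unipotent elements generating a Zariski dense subgroup of $H_j$. Their $e!$-th powers lie in $\Gamma'$. They generate a Zariski dense subgroup of $H$ which does not depend on $\Gamma'$.

The radical of $H$ is unipotent, so there is a central isogeny $\widetilde H\to H$ with $\widetilde H$ simply connected. The generators lift to unipotent elements of $\widetilde H(\bQ)$. We use the strong approximation theorem \cite[Theorem 5.4]{No2}: in a connected simply connected $\bQ$-group, a Zariski dense subgroup of an arithmetic group has open closure in the finite adelic points. The rational points of this closure form an arithmetic subgroup of $\widetilde H$. Its image in $H$ is arithmetic, and the intersection of this image with $\Gamma$ lies in every congruence subgroup of $\Gamma$ containing the generators.
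\end{proof}

For $S\in\cH$, let $\bB_S$ be the set of $x\in\bB$ at which $\fs=\operatorname{Lie}S$ is a Hodge substructure of $\fg$. We can now state the precise form of Theorem \ref{cusp}.

\begin{thm}\label{precise}
There is an integer $l$ such that for every $m\geq1$ there are an integer $e$ and a finite union $\cS\subset\cH$ of $\Gamma$-conjugacy classes of nontrivial semisimple groups with the following property. For a congruence cover $X'$, let $Z'$ be the image in $X'$ of
$$\bigcup_{S\in\cS,\ \iota(S)\leq e}\bB_S.$$
Then for every $x\in X'\setminus Z'$ there is a section $s\in H^0(\overline{X'},l(K_{\overline{X'}}+D'))$ such that
\begin{itemize}
\item $s(x)\neq0$,
\item $s$ has order at least $m$ along every component of $D'$.
\end{itemize}
\end{thm}

\begin{proof}
\emph{Choice of the data.} The bundle $K_{P_0}+D_0$ is the pull-back of an ample bundle on the Baily--Borel compactification \cite{Mum}. So there is an $l$ such that $(l-1)(K_{P_0}+D_0)-(n+2)A_0$ has no base point in $X$. The Lelong numbers of $\omega_0$-plurisubharmonic functions on $P_0$ are uniformly bounded. By Skoda's lemma there is thus $0<c_0\leq1/2$ such that $e^{-\psi}$ is integrable on $P_0$ whenever $dd^c\psi\geq-c_0\omega_0$.

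Given $m$, let $\eta=c_0/(2m)$ and choose $a_0$ with $dd^c\log|\sigma|^2\geq-a_0\eta\,\omega_0$. Let $P$, $\phi$ and $\alpha=\eta'\omega_0+\{dd^c\beta\}$, with $\eta'\leq\eta$, be given by Proposition \ref{universal}. Write $\phi_H$ for the function $\phi(\cdot,H)$ on $\widetilde P$.

The polar set of $\phi$ is compact, so the irreducible components of its preimage in $\widetilde P\times\cH^\circ$ fall into finitely many $\Gamma$-orbits. Let $T\times\{H\}$ represent one of these orbits. There are countably many rational subspaces of $\fh$, and each is a Hodge substructure on a closed analytic subset of $T$. Hence a single nonzero $\fk\subset\fh$, spanned by nilpotent elements, is a Hodge substructure on all of $T$. Let $S\in\cH$ be the subgroup of $H$ generated by the corresponding one-parameter groups. Its Lie algebra is generated by $\fk$, so it is a Hodge substructure on $T$. Being stable under a Cartan involution, $S$ is reductive. Being generated by unipotent elements, it is semisimple.

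Let $\cS$ consist of the $\Gamma$-conjugates of these groups and of the nontrivial members of $\cH$ which are normal in $G$. Then
\begin{equation}\label{poles}
\text{each pole of $\phi_H$ lies over $\bB_S$ for some $S\in\cS$ with $S\subset H$.}
\end{equation}

By (F), there is a finite set $\cF\subset\cH$ such that near any point of $\widetilde P$, the groups $H$ with $\phi_H\not\equiv0$ lie in a single conjugate $\gamma\cF\gamma^{-1}$. Since $\phi$ has compact support, any partial sum of the $\{dd^c\phi_H\}$ is at least $-C\alpha$, for a fixed $C \geq 1$. Choose an integer $L\geq C|\cF|$. Let $e_0\geq1$ bound the indices of $\langle\exp N_{\mathbf a}\rangle$ in $\Gamma\cap H_{\mathbf a}$ for $\sum a_i<a_0$. Define $e_{j+1}$ from $e_j$ by Proposition \ref{approx}, and put $e=e_L$. None of these data depends on the cover.

\smallskip
\emph{A weight on $X'$.} If some nontrivial $S\in\cH$ normal in $G$ has $\iota(S)\leq e$, then $Z'=X'$ and there is nothing to prove. We may therefore assume that all $H\in\cH$ with $\iota(H)\leq e$ lie in $\cH^\circ$. Consider the $\Gamma'$-invariant functions
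$$u_j=\sum_{\iota(H)\leq e_j}\phi_H\quad(0\leq j<L),\qquad\overline u=\frac1L\sum_{j=0}^{L-1}u_j.$$
Work near a point of $\widetilde P$, with $\gamma$ as above. For all but at most $|\cF|$ values of $j$, no member of $\gamma\cF\gamma^{-1}$ has its index $\iota$ in $(e_j,e_{j+1}]$. For such a $j$, let $H_*$ be the join of the members of index at most $e_j$. Then $\iota(H_*)\leq e_{j+1}$. Every member contained in $H_*$ thus has index at most $e_{j+1}$, hence at most $e_j$. This means that $u_j=\Phi(\cdot,H_*)$ near our point, so $\{dd^cu_j\}\geq-\alpha$. For the other values of $j$ we have $\{dd^cu_j\}\geq-C\alpha$. By the choice of $L$,
$$2\alpha+\{dd^c\overline u\}\geq0.$$
It follows that
$$u:=\overline u+2\beta+\frac1{a_0}\log|\sigma|^2$$
satisfies $dd^cu\geq-3\eta\,\omega_0$. It is bounded above, and it descends to $X'$ because the fibres of $\widetilde P\to\bB$ are compact and connected.

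Let $t=0$ be a local equation of $D'$ at a general point of one of its components. We claim that
\begin{equation}\label{boundary}
u\leq\log|t|^2+O(1).
\end{equation}
At such a point $\pi$ extends to a map to $P_0$, and the local equations $z_i$, $i\in I$, of $D_0$ pull back to $t^{a_i}$ times units, with $a_i\geq1$. If $\sum a_i\geq a_0$, the last term of $u$ gives \eqref{boundary}. Otherwise we use that the monodromy $\exp N_{\mathbf a}$ around $t=0$ belongs to $\Gamma'$. Hence $\iota(H_{\mathbf a})\leq e_0$, and $\phi_{H_{\mathbf a}}$ occurs in every $u_j$. The other terms have a sum which is bounded above, so \eqref{boundary} follows from the last property in Proposition \ref{universal}.

\smallskip
\emph{The cusp form.} Let $x\in X'\setminus Z'$. By \eqref{poles}, $\overline u$ has no pole over $x$, so $u-2\beta$ is bounded near $x$. The function $2m\beta$ descends to $P_0$, where $dd^c(2m\beta)\geq-c_0\omega_0$. Therefore $e^{-mu}$ is integrable near $x$.

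Let $\psi_x=n\log\sum|f_j|^2$, where the $f_j$ form a basis of the sections of $A_0$ vanishing at $\pi(x)$. Give $(n+2)A_0$ the singular weight $mu+\psi_x$ on $X'$. Since $3m\eta\leq1$, its curvature is at least $\omega_0$. The function $e^{-mu-\psi_x}$ is locally integrable on a punctured neighbourhood of $x$, and is not integrable at $x$. Cut off a local frame at $x$ and solve the $\dbar$-equation on the complete K\"ahler manifold $X'$ \cite{Dem}. We obtain
$$s_1\in H^0(X',K_{X'}+(n+2)A_0),\qquad s_1(x)\neq0,\qquad\int_{X'}|s_1|^2e^{-mu}<\infty.$$
By \eqref{boundary}, $s_1$ extends across the general point of each component of $D'$ and vanishes there to order at least $m$. Multiply it by the pull-back of a section of $(l-1)(K_{P_0}+D_0)-(n+2)A_0$ which is nonzero at $\pi(x)$. Logarithmic forms pull back to logarithmic forms, and sections extend in codimension $2$. The product is the required section $s$.
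\end{proof}

The general statements of the introduction follow.

\begin{proof}[Proof of Theorem \ref{cusp}]
The set $\bB_S$ is the Hodge locus of the line $\det\fs$. Its image in $X'$ is therefore closed and algebraic, a finite union of special subvarieties \cite{CDK}. Since $\cS$ consists of finitely many $\Gamma'$-conjugacy classes, $Z'$ is closed and algebraic.

For $x\in\bB_S$, the orbit $S(\bR)^+x\subset\bB_S$ is a totally geodesic complex submanifold, isomorphic to the symmetric space of $S$. Its image in $X'$ is a totally geodesic subvariety. It is non-compact, because $\Gamma\cap S$ contains nontrivial unipotent elements. The Bergman metric is induced by a fixed multiple of the Killing form of $\fg$. So the volume of the quotient of the orbit by $\Gamma\cap S(\bR)^+$ is a finite number $v_S$ which depends only on the conjugacy class of $S$. If $\iota(S)\leq e$, the image in $X'$ has volume at most $v:=e\max_{S\in\cS}v_S$.
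\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Normalize the Bergman metric to have Einstein constant $-1$, and let $-\gamma_{\bB}<0$ be the maximum of its holomorphic sectional curvature. Suppose that a section $s$ of $l(K_{\overline{X'}}+D')$ vanishes along $D'$ to order $m>l/\gamma_{\bB}$, and that $s(x)\neq0$. By \cite[Theorem 2.1]{Rou}, $\overline{X'}$ then carries a continuous pseudo-metric, positive definite at $x$, for which all holomorphic discs are distance decreasing. Hence $d_{\overline{X'}}(x,y)>0$ for all $y\neq x$. By \cite[Theorem 1]{Cad}, every subvariety through $x$ is of general type. It remains to apply Theorem \ref{cusp} with a fixed $m>l/\gamma_{\bB}$.
\end{proof}

From now on, $\cS$, $e$ and $Z'$ are those of Theorem \ref{precise} for this value of $m$. Arithmetic groups are finitely generated. So, up to $\Gamma$-conjugacy, there are finitely many pairs $(S,\Lambda)$ with $S\in\cS$ and $\Lambda\subset\Gamma\cap S$ of index at most $e$. Each such $\Lambda$ is Zariski dense in $S$.

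\begin{proof}[Proof of Corollary \ref{cor}]
If $Z'$ is not empty, then $\Gamma'$ contains one of the groups $\Lambda$. None of them lies in $\Gamma(q)$ for large $q$. By Zassenhaus's theorem, solvable linear groups of degree $d$ have derived length bounded in terms of $d$. As $\Lambda$ is not solvable, its image modulo a large prime is not solvable either. This proves (1).

For (2), let $Z$ be the image in $X$ of the union of the $\bB_S$ with $S\in\cS$ and $S\neq G$. If $\bB_S=\bB$, the normalizer of $S$ is a $\bQ$-group containing the non-compact factors of $G(\bR)^+$, so $S$ is normal and $S=G$. Hence $Z\neq X$. We have $Z'\subset\pi^{-1}(Z)$ unless $[\Gamma:\Gamma']\leq e$, and this excludes finitely many covers.
\end{proof}

\section{Siegel modular varieties}

We take $G=\operatorname{Sp}_{2g}$, acting on the Siegel space $\bH_g$ and on $V=\bQ^{2g}$. Let $\Gamma$ be the principal congruence subgroup of level $3$ of $\operatorname{Sp}(2g,\bZ)$, which is neat. Then $\cA_g(3;q)=\bH_g/\Gamma'$, where $\Gamma'\subset\Gamma$ is the stabilizer of a point $Q\in V/\bZ^{2g}$ of order $q$.

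\begin{proof}[Proof of Theorem \ref{siegel}]
A point of $Z'$ comes from some $x\in\bB_S$, where $S\in\cS$ and $\Lambda=\Gamma'\cap S$ has index at most $e$ in $\Gamma\cap S$. Let $A=V_\bR/\bZ^{2g}$ be the abelian variety at $x$. The circle defining its complex structure normalizes $S$. So the space of invariants $V^S\subsetneq V$ is a Hodge substructure, and it defines an abelian subvariety $A'\subsetneq A$. The degree of $A'$ depends only on the conjugacy class of $S$.

Since $S$ is semisimple and $\Lambda$ is Zariski dense in it, $\Lambda$ fixes no nonzero vector of $V/V^S$. Its fixed points in the torus $A/A'$ therefore form a finite group. This group contains the image of $Q$, and its order depends only on the conjugacy class of $(S,\Lambda)$. Take for $c$ a common multiple of these finitely many orders and degrees. Then $cQ\in A'$, and we conclude by Theorem \ref{main}.
\end{proof}

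For $g\geq2$, an exceptional locus of this shape cannot be avoided. Fix a principally polarized $A'$ of dimension $g-1$, with a level-$3$ structure and a point $Q$ of order $q$. Let $E$ run over the elliptic curves with a level-$3$ structure. For every $q$, the pairs $(E\times A',Q)$ describe a rational curve which meets the interior of the moduli space.

The situation is different if one marks a complete flag of subgroups in $A[q]$, with $q$ prime. The image of $\Gamma'$ modulo $q$ is then solvable. By Corollary \ref{cor}, for all large $q$ these moduli spaces are hyperbolic modulo the boundary alone. For symplectic flags this holds even though some boundary components are unramified over $\overline{X}$.

\end{document}
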